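\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\vol{\mathrm{vol}}
\def\diam{\mathrm{diam}}
\def\md{\mathrm{md}}
\def\ta{\tilde\angle}
\allowdisplaybreaks

\title[Huber's theorem in higher dimensions]{Huber's theorem in higher dimensions and the negative part of the curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that a complete Riemannian manifold of dimension $n\geq3$ which satisfies the Euclidean Sobolev inequality, and whose sectional curvature has negative part in $L^{n/2}$, is homeomorphic to the interior of a compact manifold. Each end is topologically a cone over a positively curved Alexandrov space. As in Huber's theorem for surfaces, nothing is assumed about the positive part of the curvature. If the integral is small, the manifold is homeomorphic to $\R^n$. The same method extends the Grove--Petersen--Wu finiteness theorem to integral curvature bounds, down to the critical exponent $n/2$.
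\end{abstract}
\maketitle

\section{Introduction}

Huber \cite{Huber} showed that a complete surface whose Gauss curvature has integrable negative part is a closed surface with finitely many punctures. In dimension $n\geq3$, the scale-invariant form of his hypothesis is
\begin{equation}\label{H}
\int_M(K^-)^{\frac n2}\,dV_g<+\infty,
\end{equation}
where $K(x)$ is the least sectional curvature at $x$ and $t^-=\max\{-t,0\}$. This condition alone gives no finiteness, because an infinite connected sum of tori can satisfy it (Example \ref{neck}). That example has thin necks. The customary way to exclude such collapse is to assume the Sobolev inequality
\begin{equation}\label{S0}
\Big(\int_M|u|^{\frac{2n}{n-2}}dV_g\Big)^{\frac{n-2}{n}}\leq S\int_M|\nabla u|^2dV_g,\qquad u\in C_c^\infty(M).
\end{equation}

Earlier extensions of Huber's theorem assume more structure. In \cite{CQY,CH,ACT,ChenLi,MQ}, and in the paper of Li and Wang \cite{LW} which prompted this work, the manifold is conformally flat or is conformal to a domain in a closed manifold. In \cite{BKN,TV} the curvature is controlled from both sides, and it satisfies an elliptic system or decays pointwise. The one-sided finiteness theorems of Cheeger--Gromoll \cite{CG} and Abresch \cite{Ab} need pointwise lower bounds. The closest result we know under \eqref{H} and \eqref{S0} alone concerns the first cohomology.

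\begin{thm}[Carron \cite{Ca}]\label{carron}
If a complete manifold satisfies \eqref{S0} and the negative part of its Ricci curvature is in $L^{n/2}$, then $H^1_c(M;\R)$ is finite dimensional. In particular $M$ has finitely many ends.
\end{thm}

Our main result is that the whole topological conclusion of Huber's theorem holds.

\begin{thm}\label{main}
Let $(M,g)$ be a complete manifold of dimension $n\geq3$ satisfying \eqref{H} and \eqref{S0}. Then $M$ is homeomorphic to the interior of a compact topological manifold $P$. For each component $Q$ of $\partial P$ there is a compact Alexandrov space $\Sigma$ of curvature $\geq1$ such that $Q\times\R$ is homeomorphic to $\Sigma\times\R$. In particular $\pi_1(Q)$ is finite.
\end{thm}

\begin{rem}
Thus $M$ is compactified by adding finitely many cone points. The theorem fails if \eqref{S0} is dropped, if $n/2$ is replaced by any other exponent, or, for $n\geq4$, if sectional curvature is replaced by Ricci curvature. Every closed positively curved $(n-1)$-manifold occurs as $\Sigma$, so in general the added points cannot be manifold or orbifold points. See Section 6.
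\end{rem}

When the integral is small there is no topology at all.

\begin{thm}\label{gap}
There is $\epsilon=\epsilon(n,S)>0$ such that a complete $n$-manifold satisfying \eqref{S0} and $\|K^-\|_{L^{n/2}}\leq\epsilon$ is homeomorphic to $\R^n$, and hence diffeomorphic to $\R^n$ if $n\neq4$.
\end{thm}

Lee and Lee \cite{LL} obtained a diffeomorphism with $\R^n$ by Ricci flow. They assume \eqref{S0}, smallness of the full curvature tensor in $L^{n/2}$, and a Euclidean upper bound for the volumes of all balls, and they ask whether the last assumption is needed. For $n\neq4$, Theorem \ref{gap} removes it, together with all control of the positive curvature.

Next we consider closed manifolds, for which the Sobolev inequality reads
\begin{equation}\label{S1}
\Big(\int_M|u|^{\frac{2n}{n-2}}dV_g\Big)^{\frac{n-2}{n}}\leq S\int_M(|\nabla u|^2+u^2)\,dV_g.
\end{equation}

\begin{thm}\label{finite}
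There is $\epsilon=\epsilon(n,S,V)>0$ such that the closed $n$-manifolds satisfying \eqref{S1}, $\vol(M,g)\leq V$ and $\|(K+1)^-\|_{L^{n/2}}\leq\epsilon$ fall into finitely many homeomorphism types, and hence into finitely many diffeomorphism types if $n\neq4$.
\end{thm}

\begin{cor}\label{Lp}
For $p>n/2$ there is $\epsilon=\epsilon(n,p,v_0,D)>0$ such that the same conclusion holds for the closed $n$-manifolds with $\vol\geq v_0$, $\diam\leq D$ and $\|(K+1)^-\|_{L^p}\leq\epsilon$.
\end{cor}

The case $\epsilon=0$ is the finiteness theorem of Grove--Petersen--Wu \cite{GPW} and Perelman \cite{Pe}. Petersen, Shteingold and Wei \cite{PSW} studied Grove--Petersen finiteness under integral bounds, by means of a tube estimate which requires $p>n-1$.

The difficulty is that any given geodesic may cross a region of very negative curvature, so Toponogov's theorem and critical point theory are not available. We proceed in three steps.

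First we change the metric conformally so that a Bakry--\'Emery tensor becomes nonnegative outside a compact set. This is the time change of Sturm \cite{St}, which Carron, Mondello and Tewodrose \cite{CMT} used under a Kato bound. At the critical exponent the conformal factor need not be bounded. Still, the new metric is complete and Ahlfors regular, and its negative sectional curvature is small on average at every scale.

Second, the segment inequality of Cheeger and Colding \cite{CC} shows that most triangles almost satisfy Toponogov's comparison. Hence limits are Alexandrov spaces.

Third, we turn Gromov--Hausdorff approximations into homeomorphisms by induction on the scale. Here we combine Perelman's stability theorem and gluing method \cite{Pe,Ka} with a blow-up argument like Anderson's \cite{An}. In the study of the ends we also use Liu's covering argument \cite{Liu} and, as in \cite{TV}, finiteness of a first cohomology group.

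Section 2 collects the tools. The conformal metric is constructed in Section 3. Section 4 treats topological stability and proves Theorems \ref{gap} and \ref{finite}. Theorem \ref{main} is proved in Section 5, and Section 6 contains the examples.

\section{Preliminaries}

Riemannian manifolds are smooth, connected and without boundary. We assume $n\geq3$ and put $N=2n-2$. If $B=B(x,r)$, then $tB=B(x,tr)$. We write $d_x=d(x,\cdot)$. Geodesics are minimizing and have unit speed.

\subsection{Weighted manifolds}
For a metric $\hat g$ and a measure $dm=e^{-\psi}dV_{\hat g}$, put
$$
L=\Delta-\langle\nabla\psi,\nabla\cdot\rangle,\qquad Ric_N=Ric+\nabla^2\psi-\frac{d\psi\otimes d\psi}{N-n}.
$$
Averages are taken with respect to $m$. Suppose that $B=B(x,r)$ satisfies
\begin{equation}\label{ball}
100B\Subset M,\qquad 100B\neq M,\qquad Ric_N\geq-nr^{-2}\ \text{ on }100B.
\end{equation}
By the weighted Bishop--Gromov comparison \cite{Qi}, $m$ is doubling on $20B$, and the Poincar\'e, Sobolev and John--Nirenberg inequalities hold there. Moser's theory therefore applies to $L$, with constants depending only on $n$; see \cite{SC}. In particular there is $q_0(n)>1$ such that every $w>0$ with $Lw\leq r^{-2}w$ satisfies
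\begin{equation}\label{harnack}
\Big(\fint_{16B}w^{q_0}\Big)^{1/q_0}\leq C\inf_{16B}w,\qquad r^2\fint_{8B}|\nabla\log w|^2\leq C.
\end{equation}

\begin{lem}\label{CZ}
If $B$ satisfies \eqref{ball} and $u$ is smooth, then
$$
r^2\fint_B|\nabla^2u|\leq Cr^2\Big(\fint_{4B}|Lu|^{6/5}\Big)^{5/6}+C\fint_{4B}|u|.
$$
\end{lem}

\begin{proof}
Normalize $r=m(B)=1$. Integrating Bochner's formula against the square of a Lipschitz cutoff, and using Caccioppoli's inequality, we get
\begin{equation}\label{L2}
\int_B|\nabla^2u|^2dm\leq C\int_{3B}(|Lu|^2+u^2)\,dm.
\end{equation}
Let $G$ be the inverse of $-L$ on $8B$ with Dirichlet conditions. A fixed proportion of $16B$ lies outside $8B$, so the Sobolev inequality holds on $W_0^{1,2}(8B)$ without a zero order term. Thus $G$ is bounded on $L^2$ and $L^\infty$, and by symmetry on $L^1$.

For a $2$-tensor $T\in L^2$ vanishing outside $B$, define $v_T\in L^2(8B)$ by
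$$
\int v_Tf\,dm=\int\langle T,\nabla^2Gf\rangle\,dm\qquad\text{for all }f\in L^2(8B).
$$
Then $\|v_T\|_2\leq C\|T\|_2$ by \eqref{L2}. Taking $f=-L\phi$, we see that $v_T$ is $L$-harmonic on any open set where $T$ vanishes.

Assume $|T|\leq1$, and let $\omega(B')$ be the $L^2$ mean oscillation of $v_T$ on a ball $B'$ of radius at most $1$ centered in $6B$. On $B'$, the function $v_T$ is the sum of $v_{T1_{B'}}$, whose mean square is at most $C$, and an $L$-harmonic function. The H\"older estimate for the latter gives $\theta(n)\in(0,1)$ with $\omega(\theta B')\leq\frac12\omega(B')+C$. By iteration $\omega\leq C$, and the John--Nirenberg inequality gives $\|v_T\|_{L^6(4B)}\leq C$. By duality,
$$
\int_B|\nabla^2Gf|\,dm\leq C\|f\|_{6/5}\qquad\text{for }f=-1_{4B}Lu.
$$
Finally $u-Gf$ is $L$-harmonic on $4B$. By \eqref{L2} and the mean value inequality, the integral over $B$ of the norm of its Hessian is at most $C\|u-Gf\|_{L^1(4B)}\leq C\|u\|_{L^1(4B)}+C\|f\|_1$.
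\end{proof}

Now let $\hat g$ be complete. Suppose that all geodesics $\gamma_{xy}$ from $A_0$ to $A_1$ have length at most $\ell$ and lie in a set $W$ on which $Ric_N\geq-\Lambda\ell^{-2}$. The segment inequality states that, for $f\geq0$,
\begin{equation}\label{segment}
\int_{A_0\times A_1}\Big(\int_{\gamma_{xy}}f\Big)dm\,dm\leq C(n,\Lambda)\,\ell\,\big(m(A_0)+m(A_1)\big)\int_Wf\,dm.
\end{equation}
The proof in \cite[Theorem 2.11]{CC} uses only the Jacobian comparison along these geodesics, so it applies here.

Let $\hat K$ be the least sectional curvature of $\hat g$ and let $\kappa\in\{0,1\}$. Put $\md(t)=t^2/2$ if $\kappa=0$ and $\md(t)=\cosh t-1$ if $\kappa=1$. Define
$$
I(x,y)=\int_{\gamma_{xy}}(\hat K+\kappa)^-,
$$
with $I=+\infty$ when $y$ is in the cut locus of $x$. Consider the excess of the largest principal curvature of the spheres about $x$ over its value in constant curvature $-\kappa$. By the Riccati equation, its radial derivative is at most $(\hat K+\kappa)^-$ wherever it is positive. So the excess is at most $I$. Hence, if $J$ is the Riemannian Jacobian of $\exp_x$ in polar coordinates,
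\begin{equation}\label{riccati}
\begin{gathered}
\nabla^2\md(d_x)\leq\big(1+\kappa\,\md(d_x)+\md'(d_x)I(x,\cdot)\big)\hat g,\\
J\leq\md'(d_x)^{n-1}e^{(n-1)d_xI(x,\cdot)}.
\end{gathered}
\end{equation}

\subsection{Alexandrov spaces}
We refer to \cite{BGP,BBI} for the basic theory. For $v>0$, let $\A=\A(n,v)$ be the class of complete $n$-dimensional Alexandrov spaces of curvature $\geq-1$ in which $\mathcal H^n(B(y,r))\geq vr^n$ for all $y$ and all $r\leq1$. With arbitrary base points, $\A$ is compact in the pointed Gromov--Hausdorff topology. It is preserved when distances are multiplied by a number larger than $1$.

The \emph{distortion} of a map $a$ is $\sup|d(a(z),a(z'))-d(z,z')|$. A \emph{$\delta$-approximation} is a map $a$ defined on a ball $B(y,1/\delta)$, with distortion at most $\delta$, whose image is $\delta$-dense in $B(a(y),1/2\delta)$. An open embedding $e$ of a ball $B(y,R)\subset Y\in\A$ into a length space, with distortion at most $\eta$, satisfies
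\begin{equation}\label{onto}
e(B(y,R))\supset B(e(y),R-\eta),
\end{equation}
because balls in the target are connected.

We use two classical theorems.

\emph{Perelman's stability theorem} \cite{Pe}, \cite[Section 7]{Ka}. If $(Y_i,y_i)\to(Y,y)$ in $\A$, then on each ball of $Y$ the Gromov--Hausdorff approximations into $Y_i$ are, for large $i$, within $o(1)$ of open embeddings.

\emph{The Edwards--Kirby theorem} \cite[Theorem 5.1]{EK}. Let $U$ be open in a topological manifold, let $D\subset U$ be compact, and let $f_i$ be open embeddings of $U$ converging uniformly to the inclusion. Then, for large $i$, the maps $f_i|_D$ extend to homeomorphisms which are supported in a fixed compact subset of $U$ and converge to the identity.

\begin{lem}\label{uniform}
For every $\eta\in(0,1)$ there is $\delta=\delta(\eta,n,v)>0$ such that the following hold for $Y,Y'\in\A$ and $y\in Y$.
\begin{itemize}
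\item[1)] Every $\delta$-approximation $B(y,1/\delta)\to Y'$ is, on $B(y,1/\eta)$, within $\eta$ of an open embedding.
\item[2)] Let $B(y,10)$ be a topological manifold and let $D\subset\overline B(y,6)$ be closed. If $f$ is an open embedding of the $\eta$-neighborhood of $D$ into $Y$ which moves points by at most $\delta$, then $f|_D$ extends to a homeomorphism of $Y$ which moves points by at most $\eta$.
\end{itemize}
\end{lem}

\begin{proof}
Take counterexamples with $\delta_i\to0$. We may assume $(Y_i,y_i)\to(Y,y)$. Let $e_i$ be the stability embeddings of a large ball of $Y$ into $Y_i$.

In 1), the spaces $Y_i'$ also converge to $Y$, through the given approximations composed with $e_i$. If $e_i'$ are the corresponding stability embeddings, then $e_i'\circ e_i^{-1}$ is the required map.

In 2), the ball $B(y,9)$ is a manifold, and we may assume $e_i^{-1}(D_i)\to D$ in the Hausdorff distance. The maps $e_i^{-1}f_ie_i$ converge to the inclusion on the $\eta/2$-neighborhood of $D$. Apply the Edwards--Kirby theorem to the closed $\eta/4$-neighborhood of $D$, and conjugate back by $e_i$.
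\end{proof}

\section{The conformal metric}

We treat two cases together. In the \emph{open case}, $\kappa=0$ and $(M,g)$ is as in Theorem \ref{main}; note that \eqref{S0} forces $M$ to be noncompact. In the \emph{closed case}, $\kappa=1$ and $(M,g)$ is closed and satisfies \eqref{S1}. Constants in this section depend only on $n$ and $S$.

For a smooth function $h$, put
$$
\hat g=e^{2h}g,\qquad dm=e^{2h}dV_g=e^{-(n-2)h}dV_{\hat g}.
$$
From now on balls, distances and derivatives refer to $\hat g$ unless marked otherwise. We have $L=e^{-2h}\Delta_g$ and $|\nabla u|^2dm=|\nabla u|_g^2dV_g$. The formulas for a conformal change give
\begin{gather}
Ric_N=Ric_g-(\Delta_gh)g-2(n-2)\,dh\otimes dh,\label{ric}\\
\hat K\geq e^{-2h}K-2|\nabla^2h|.\label{sec}
\end{gather}
Given a compact set $Z$, we call $B=B(x,r)$ \emph{admissible} if $\kappa r\leq1$, $100B\Subset M$, $100B\neq M$ and $100B\cap Z=\emptyset$. We write
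$$
h_B=\inf_{8B}h,\qquad \beta(B)=\fint_{8B}(h-h_B)+r^2\fint_B(\hat K+\kappa)^-.
$$

\begin{pro}\label{conf}
There are $\tau_0,\epsilon_0\in(0,1)$ and $A>1$ with the following property. Let $0<\tau\leq\tau_0$. In the closed case, assume
\begin{equation}\label{small}
\|(K+\kappa)^-\|_{L^{n/2}(g)}\leq\epsilon_0\tau/4n.
\end{equation}
Then there are a smooth function $h$ and a compact set $Z$, empty whenever \eqref{small} holds, such that $\hat g$ is complete and $Ric_N\geq-n\kappa$ outside $Z$. Moreover:
\begin{itemize}
\item[1)] Every admissible ball $B=B(x,r)$ satisfies $\beta(B)\leq A\tau$ and
\begin{gather*}
A^{-1}r^n\leq\vol(B,\hat g)\leq Ar^n,\\
m(B)\leq Ae^{-(n-2)h_B}r^n,\qquad \vol(B,g)\geq A^{-1}e^{-nh_B}r^n.
\end{gather*}
\item[2)] In the open case, $\beta(B)\to0$ along any sequence of admissible balls for which $8B$ leaves every compact set.
\item[3)] In the closed case, $\diam(M,\hat g)\geq A^{-1}$ and $\min\{\diam(M,\hat g),\tau^{-1}\}\leq A\vol(M,g)$.
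\end{itemize}
\end{pro}

\begin{proof}
\emph{Step 1: construction.} In the open case let $\lambda_k=2^k/\tau$ for $k\geq1$. In the closed case we use only $k=1$, with $\lambda_1=1/\tau$. Thus $\sum\lambda_k^{-1}=\tau$. Using \eqref{H} or \eqref{small} and a partition of unity, choose smooth functions $W_k\geq0$, with compact and locally finite supports, such that
$$
\|W_k\|_{L^{n/2}(g)}\leq\epsilon_0,\qquad \sum_k\lambda_k^{-1}W_k\geq(n-1)(K+\kappa)^-\ \text{ outside a compact set }Z.
$$
Under \eqref{small} we can take $Z=\emptyset$. By the H\"older and Sobolev inequalities,
\begin{equation}\label{form}
\int W_ku^2dV_g\leq\epsilon_0S\int(|\nabla u|_g^2+\kappa u^2)\,dV_g.
\end{equation}We assume $\epsilon_0S\leq\frac12$, and we find $w_k>0$ with
$$
-\Delta_gw_k=(W_k-c)w_k,\qquad 0\leq c\leq\kappa.
$$
In the closed case, $w_1$ is the first eigenfunction of $-\Delta_g-W_1$, normalized by $\min w_1=1$. The bounds on $c$ follow from \eqref{form} and from testing with constants.

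In the open case, the Lax--Milgram theorem in the completion of $C_c^\infty$ for the Dirichlet norm gives $u_k\in L^{2n/(n-2)}$ with $-\Delta_gu_k=W_k(1+u_k)$. Testing with $u_k^-$ shows that $u_k\geq0$. Since $u_k$ is harmonic outside a compact set, \eqref{S0} and Moser iteration on unit $g$-balls show that $u_k\to0$ at infinity. Fix $p\in M$ and put $w_k=(1+u_k)/(1+u_k(p))$.

Let $h_k=\lambda_k^{-1}\log w_k$ and $h=\sum h_k$. On a given bounded domain all but finitely many $w_k$ are harmonic, so the series converges smoothly by Harnack's inequality. In the closed case $\min h=0$. Outside $Z$, the Cauchy--Schwarz inequality gives
$$
-\Delta_gh=\sum_k\big(\lambda_k|\nabla h_k|_g^2+\lambda_k^{-1}W_k\big)-c\tau\geq\tau^{-1}|\nabla h|_g^2+(n-1)(K+\kappa)^--\kappa\tau.
$$
If $\tau\leq1/2n$, then \eqref{ric} yields $Ric_N\geq-n\kappa\hat g$ there. So admissible balls satisfy \eqref{ball}.

\emph{Step 2: oscillation of $h$.} Let $B$ be admissible. Since $Lw_k\leq\kappa w_k$, \eqref{harnack} applies to $w_k$. For $q_0\leq q\leq6$ and a cutoff $\phi$, testing the equation with $\phi^2w_k^{q-1}$ gives
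$$
\int|\nabla(\phi w_k^{q/2})|^2dm\leq C\int|\nabla\phi|^2w_k^q\,dm+C\int W_k\phi^2w_k^q\,dV_g.
$$
We fix $\epsilon_0$ so small that, by \eqref{form}, the last term is absorbed up to $\kappa\int\phi^2w_k^qdm$. Finitely many steps of Moser iteration then give
\begin{equation}\label{w6}
\Big(\fint_{8B}w_k^6\Big)^{1/6}\leq C\inf_{8B}w_k.
\end{equation}
On $8B$ we have $0\leq h-h_B\leq\sum\lambda_k^{-1}\log(w_k/\inf_{8B}w_k)$. By convexity of the exponential,
\begin{equation}\label{exp}
\fint_{8B}e^{(h-h_B)/\tau}\leq C,\qquad\fint_{8B}(h-h_B)\leq C\tau.
\end{equation}
Call two admissible balls $B,B'$ \emph{adjacent} if they meet and their radii agree within a factor $2$. Comparing both $h_B$ and $h_{B'}$ with the average of $h$ on $B'$, we get
\begin{equation}\label{chain}
|h_B-h_{B'}|\leq C\fint_{8B}(h-h_B)+C\fint_{8B'}(h-h_{B'})\leq C\tau.
\end{equation}

\emph{Step 3: completeness.} Suppose that $T=\sup\{R:B(p,R)\Subset M\}$ is finite. A limit of shortest curves from $p$ to the boundaries of an exhaustion is a geodesic $\gamma:[0,T)\to M$ which leaves every compact set. For $t$ near $T$ the ball $B(\gamma(t),(T-t)/200)$ is admissible. A bounded number of adjacent balls of this kind suffices to halve $T-t$. So \eqref{chain} gives
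$$
h(\gamma(t))\geq C\tau\log(T-t)-O(1).
$$
If $C\tau_0<1$, the $g$-length $\int_0^Te^{-h(\gamma(t))}dt$ is finite. This contradicts the completeness of $g$.

\emph{Step 4: lower volume bounds.} Apply the Sobolev inequality of $g$ to a cutoff which equals $1$ on $B$ and is supported in $2B$. With \eqref{exp} and Jensen's inequality we get
$$
\vol(B,g)^{\frac{n-2}n}\leq Cr^{-2}m(B),\qquad \vol(B,g)=\int_Be^{-2h}dm\geq C^{-1}e^{-2h_B}m(B).
$$
Hence $m(B)\geq C^{-1}e^{-(n-2)h_B}r^n$, and both lower bounds in 1) follow. For any function $W\geq0$ we have $(e^{-2h}W)^{n/2}dm=e^{-(n-2)h}W^{n/2}dV_g$. Therefore
\begin{equation}\label{pot}
r^2\Big(\fint_{8B}(e^{-2h}W)^{\frac n2}\Big)^{\frac2n}\leq C\|W\|_{L^{n/2}(8B,g)}.
\end{equation}

\emph{Step 5: curvature.} We have $|Lw_k|\leq(e^{-2h}W_k+\kappa)w_k$ and $\frac2n+\frac16\leq\frac56$. By \eqref{w6}, \eqref{pot} and Lemma \ref{CZ}, $r^2\fint_B|\nabla^2w_k|\leq C\inf_{8B}w_k$. Together with \eqref{harnack} and \eqref{w6}, this gives
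\begin{equation}\label{hk}
r^2\fint_B|\nabla^2h_k|+\fint_{8B}\big(h_k-\inf_{8B}h_k\big)\leq C\lambda_k^{-1}.
\end{equation}
By \eqref{sec}, and since $h\geq0$ when $\kappa=1$,
$$
(\hat K+\kappa)^-\leq e^{-2h}(K+\kappa)^-+2|\nabla^2h|.
$$
Summing \eqref{hk} and using \eqref{pot} with $W=(K+\kappa)^-$, we obtain $\beta(B)\leq C\tau$.

In the open case, let $8B$ leave every compact set. For fixed $k$, the function $u_k$ is eventually $L$-harmonic on $8B$, and $\sup_{8B}u_k\to0$. By Lemma \ref{CZ} and Caccioppoli's inequality, the left side of \eqref{hk} tends to $0$. Also $\|K^-\|_{L^{n/2}(8B,g)}\to0$. So 2) follows by dominated convergence in $k$.

\emph{Step 6: upper volume bounds.} Apply \eqref{segment} with $A_0=A_1=\frac12B$ and $f=(\hat K+\kappa)^-$. We find $x'\in\frac12B$ and a set $E\subset\frac12B$ with $m(E)\geq C^{-1}m(B)$ on which $rI(x',\cdot)\leq C$. The Jacobian bound in \eqref{riccati} gives
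$$
e^{(n-2)h_B}m(E)\leq\vol(E,\hat g)\leq Cr^n.
$$
This bounds $m(B)$. By \eqref{exp}, $\vol(B,\hat g)\leq Ce^{(n-2)h_B}m(B)\leq Cr^n$.

\emph{Step 7: diameter.} In the closed case let $D=\diam(M,\hat g)$. Taking $u=1$ in \eqref{S1} gives $\vol(M,\hat g)\geq\vol(M,g)\geq S^{-n/2}$. If $D\leq300$, then $M$ is covered by $C$ admissible balls of radius $D/300$. So $S^{-n/2}\leq CD^n$, and 3) follows.

If $D>300$, unit balls are admissible. Along a geodesic starting at a minimum of $h$ there are $C^{-1}\min\{D,\tau^{-1}\}$ disjoint unit balls with $h_B\leq C$, by \eqref{chain}. Each has $g$-volume at least $C^{-1}$, and 3) follows again.
\end{proof}

In a Gromov--Hausdorff limit of such metrics, the volume bounds in 1) pass to a limit measure. They show that a limit of admissible balls of radius $r$ has Hausdorff dimension $n$ and $\mathcal H^n$-measure at least $c(n)A^{-2}r^n$. From now on $\A$ is defined with $v=c(n)A^{-2}(1000A)^{-n}$.

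\section{Comparison and topological stability}

We write $\ta(x,y,x')$ for the comparison angle at $y$ in the plane of curvature $-\kappa$.

\begin{lem}\label{topo}
Let $(M_i,\hat g_i,m_i)$ be complete weighted $n$-manifolds converging in the pointed Gromov--Hausdorff sense to a proper space $X$, and let $U\subset X$ be open. Assume that for each $z\in U$ there are $s>0$ and $z_i\to z$ such that
$$
Ric_N\geq-n\ \text{ on }B(z_i,100s)\text{ for large }i,\qquad\fint_{B(z_i,s)}(\hat K+\kappa)^-\to0.
$$
Let $y\in U$ and $x_1,x_2,x_3\neq y$. Suppose that, whenever $a<b$, all geodesics from $y$ to $x_b$, and all geodesics from $x_a$ to points of these, lie in $U$. Then
\begin{equation}\label{four}
\sum_{a<b}\ta(x_a,y,x_b)\leq2\pi.
\end{equation}
In particular $U$ has curvature $\geq-\kappa$ locally, and $X$ is an Alexandrov space of curvature $\geq-\kappa$ if $U=X$.
\end{lem}

\begin{proof}
The geodesics in the statement fill a compact connected subset of $U$. Cover it by finitely many of the balls $B(z,s)$ centered on it, and let $W\subset M_i$ be the union of the corresponding balls. Let $A_0,\dots,A_3\subset M_i$ be the balls of radius $\sigma$ about points converging to $y,x_1,x_2,x_3$. Let $W_b$ be the union of the geodesics from $A_0$ to $A_b$. If $\sigma$ is small and $i$ is large, all geodesics from $A_a$ to $W_b$, $a<b$, lie in $W$.

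Normalize $m_i(W)=1$. By doubling along chains of balls, $m_i(A_a)$ is bounded below independently of $i$. Also $\int_W(\hat K+\kappa)^-dm_i\to0$. Two applications of \eqref{segment} give
$$
\int_{A_a\times A_0\times A_b}\Big(\int_{\gamma_{y'x_b'}}I(x_a',\cdot)\Big)\leq C\int_{A_a\times W_b}I\leq C\int_W(\hat K+\kappa)^-dm_i\to0.
$$
So we can choose $y'\in A_0$ and $x_a'\in A_a$, outside the cut locus of $y'$, such that the inner integral tends to $0$ for all three pairs $a<b$.

Put $\gamma=\gamma_{y'x_b'}$ and $\phi(t)=\md(d(x_a',\gamma(t)))$. The function $\phi$ is semiconcave, and $\gamma(t)$ is outside the cut locus of $x_a'$ for almost every $t$. By \eqref{riccati},
$$
\phi''\leq1+\kappa\phi+CI(x_a',\gamma(t))
$$
in the sense of distributions. Moreover $\phi'(0)=-\md'(d(x_a',y'))\cos\alpha_{ab}$, where $\alpha_{ab}$ is the Riemannian angle at $y'$ between the geodesics to $x_a'$ and $x_b'$. Integrating, we get $\ta(x_a',y',x_b')\leq\alpha_{ab}+o(1)$. The three angles $\alpha_{ab}$ have sum at most $2\pi$. Let $i\to\infty$ and then $\sigma\to0$.
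\end{proof}

Let $x$ be a point of a complete Riemannian manifold $M$. We say that $(x,r)$ is \emph{$\eta$-regular} if there are $Y\in\A$, $y\in Y$ and an open embedding
$$
e:B(y,1/\eta)\to(M,d/r)
$$
which has distortion at most $\eta$ and satisfies $d(e(y),x)\leq\eta r$. The next lemma improves a fixed amount of regularity at small scales to an arbitrarily good one at large scales.

\begin{lem}\label{glue}
There is $\eta_0(n,v)>0$ with the following property. Let complete Riemannian $n$-manifolds $M_i$ converge to a proper space $X$, with Gromov--Hausdorff approximations $a_i:X\to M_i$. Let $\Omega\subset X$ be a bounded open set contained in a subspace of $X$ which belongs to $\A$. Suppose that there is $r_0>0$ such that, for large $i$, the pair $(a_i(z),r)$ is $\eta_0$-regular for all $z\in\Omega$ and $r\leq r_0$.

Then for each compact $D\subset\Omega$, each $s>0$ and all large $i$, there is an open embedding of a neighborhood of $D$ into $M_i$ which is within $s$ of $a_i$. In particular $\Omega$ is a topological manifold.
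\end{lem}

\begin{proof}
We may assume that $s\leq\min\{r_0,1\}$ and that the $s/\eta_0$-neighborhood of $D$ lies in $\Omega$. Rescale so that $s=1$. Choose a maximal $1$-separated set $\{z_\alpha\}\subset D$. Color it with $l=l(n)$ colors so that points of the same color are more than $20$ apart. Put $\sigma_l=1/10l$, and choose $\sigma_{l-1},\dots,\sigma_1>0$ in turn with
$$
3\sigma_k\leq\min\{\sigma_{k+1},\delta(\sigma_{k+1}/3)\},
$$
where $\delta$ is the function of Lemma \ref{uniform}. For large $i$ the distortion of $a_i$ on $\Omega$ is at most $\sigma_1$.

Let $e$ be the embedding given by the regularity of $(a_i(z_\alpha),1)$. By \eqref{onto}, $e^{-1}a_i$ restricts to a $10\eta_0$-approximation centered at $z_\alpha$ when $i$ is large. If $\eta_0$ is small in terms of $\sigma_1$, then Lemma \ref{uniform} 1), followed by $e$, gives an open embedding
$$
e_\alpha:B(z_\alpha,10)\to M_i,\qquad d(e_\alpha,a_i)\leq\sigma_1.
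$$

Let $\rho_k=3-k/l$, and let $U_k$ be the union of the balls $B(z_\alpha,\rho_k)$ of color at most $k$. We construct open embeddings $E_k:U_k\to M_i$ with $d(E_k,a_i)\leq\sigma_k$. Then $E_l$ is the required map. For $E_1$ we use the $e_\alpha$ of the first color.

Suppose $E_k$ is given. Let $U_k'\subset U_k$ be obtained by shrinking the radii to $\rho_{k+1}$, and let $\alpha$ have color $k+1$. By \eqref{onto}, $e_\alpha^{-1}E_k$ is defined on $U_k\cap B(z_\alpha,7)$, and it moves points by at most $3\sigma_k$. By Lemma \ref{uniform} 2), it agrees on $\overline{U_k'}\cap\overline B(z_\alpha,6)$ with a homeomorphism $\Phi_\alpha$ which moves points by at most $\sigma_{k+1}/3$. Define
$$
E_{k+1}=E_k\ \text{ on }U_k',\qquad E_{k+1}=e_\alpha\Phi_\alpha\ \text{ on }B(z_\alpha,\rho_{k+1}).
$$
This is a well defined local homeomorphism, and $d(E_{k+1},a_i)\leq2\sigma_1+\sigma_{k+1}/3\leq\sigma_{k+1}$. Two points with the same image are less than $1$ apart. So either both lie in $U_k'$, or both lie in some $U_{k+1}\cap B(z_\alpha,4)$ with $\alpha$ of color $k+1$, where $E_{k+1}=e_\alpha\Phi_\alpha$. In both cases they coincide.
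\end{proof}

In a complete weighted manifold, call $B(x,R)$ \emph{$\delta$-good} if $Ric_N\geq-R^{-2}$ on it and, for all $z\in B(x,R)$ and $s\leq R$,
$$
A^{-1}s^n\leq\vol(B(z,s),\hat g)\leq As^n,\qquad s^2\fint_{B(z,s)}\hat K^-\leq\delta.
$$

\begin{pro}\label{reg}
For every $\eta\in(0,\eta_0]$ there is $\delta=\delta(\eta,n,A)>0$ such that, if $B(x,R)$ is $\delta$-good, then $(x,r)$ is $\eta$-regular for all $r\leq\delta R$.
\end{pro}

\begin{proof}
Let $\rho(z)$ be the supremum of the $r$ such that $(z,s)$ is $\eta$-regular for all $s<r$. Normal coordinates show that $\rho$ has a positive lower bound on compact sets. Suppose that $B(x_i,R_i)\subset M_i$ is $\delta_i$-good, with $\delta_i\to0$ and $\rho(x_i)\leq\delta_iR_i$.

Choose $z_i\in B(x_i,R_i)$ at which $\rho(z)/(R_i-d(z,x_i))$ is at most twice its infimum, and rescale so that $\rho(z_i)=1$. Then $R_i-d(z_i,x_i)\to\infty$, and $\rho\geq\frac14$ on balls about $z_i$ whose radii tend to infinity. By the volume bounds, a subsequence of $(M_i,z_i)$ converges to a proper space $(X,z)$. By Lemma \ref{topo}, $X$ has curvature $\geq0$, and the volume bounds hold in $X$ at all scales. So all rescalings of $X$ belong to $\A$.

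Lemma \ref{glue} gives open embeddings of $B(z,3/\eta)$ into $M_i$ whose distance from the approximations tends to $0$. Thus, for large $i$, $(z_i,r)$ is $\eta$-regular for all $r\in[\frac12,2]$. This contradicts $\rho(z_i)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
We first claim that, for some $\eta(n,v)\leq\eta_0$, the $\eta$-regularity of $(p,r)$ implies that $B(p,\eta r)$ lies in an open set homeomorphic to $\R^n$. Otherwise, take counterexamples with $\eta_i\to0$ and $r=1$, whose models converge to $(Y,y)$. By the stability theorem, there are open embeddings of $B(y,1)$ into $M_i$, with distortion $o(1)$, which send $y$ within $o(1)$ of $p_i$. So $y$ has a neighborhood in $B(y,1)$ homeomorphic to $\R^n$. By \eqref{onto}, its image contains a ball of fixed radius about $p_i$, a contradiction.

Take $\delta$ from Proposition \ref{reg} for this $\eta$. Choose $\tau\leq\tau_0$ with $A\tau\leq\delta$, and let $\epsilon=\epsilon_0\tau/4n$. In Proposition \ref{conf} we have $Z=\emptyset$, so every ball is admissible and $\delta$-good. Hence $(p,r)$ is $\eta$-regular for all $r$, and every compact subset of $M$ lies in an open $n$-cell. By Brown's theorem \cite{Br}, $M$ is homeomorphic to $\R^n$.
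\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
If the theorem fails, there are pairwise non-homeomorphic $M_i$ satisfying the hypotheses with $\epsilon_i\to0$. Apply Proposition \ref{conf} with $\tau_i=4n\epsilon_i/\epsilon_0\to0$. By 3), the diameters of $\hat g_i$ are bounded above and below for large $i$. By 1) and Lemma \ref{topo}, a subsequence converges to a compact space $X\in\A$.

Let $\delta$ correspond to $\eta_0$ in Proposition \ref{reg}. On admissible balls $s^2\fint\hat K^-\leq A\tau_i+s^2$. So all balls of some fixed small radius are $\delta$-good for large $i$. Lemma \ref{glue} with $D=\Omega=X$ gives open embeddings $X\to M_i$. They are onto, because $X$ is compact and $M_i$ is connected. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Lp}]
For small $\epsilon$, the volume comparison of Petersen and Wei \cite{PW} bounds $\vol(M,g)$ from above, and bounds $r^{-n}\vol(B^g(x,r),g)$ from above and below for $r\leq1$. The local Sobolev inequality of Dai, Wei and Zhang \cite{DWZ} on balls of a fixed small radius, and a partition of unity, then give \eqref{S1} with $S=S(n,p,v_0,D)$. Now use H\"older's inequality and Theorem \ref{finite}.
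\end{proof}

\section{The ends}

Let $(M,g)$ be as in Theorem \ref{main}. Fix $\hat g$, $m$ and $Z$ from Proposition \ref{conf} with $\tau=\tau_0$. Let $Z\subset B(p,a)$ and write $|x|=d(p,x)$. The ball $B(x,r)$ is admissible if $|x|\geq2a$ and $r\leq|x|/200$. Constants may now depend on $M$.

\begin{lem}\label{cover}
For each $\sigma\in(0,1)$ there is $C(\sigma)$ such that, for all large $R$, the ball $B(p,R)$ is covered by $C(\sigma)$ balls of radius $\sigma R$.
\end{lem}

\begin{proof}
We follow \cite{Liu}. Cover $\{|x|=2a\}$ by $l$ closed sets of diameter less than $a$. The points joined to $p$ by a geodesic through a given one of these sets form a \emph{sector}. Two points $x,y$ of one sector satisfy $d(x,y)<|x|+|y|-3a$, so every geodesic between them avoids $Z$.

Let $s=\sigma R/1000$, and let $B_j$ be disjoint balls of radius $s$ centered in $B(p,R)\setminus B(p,\sigma R)$. For each $j$ choose a sector $E$ with $m(B_j\cap E)\geq m(B_j)/l$, and a point $y\in B_j\cap E$. The Bishop--Gromov comparison along the geodesics from $y$ to $E$, followed by doubling, gives
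$$
m(E\cap B(p,2R))\leq(4R/s)^Nm(B(y,s))\leq Cl\sigma^{-N}m(B_j\cap E).
$$
So each sector is chosen at most $Cl\sigma^{-N}$ times, which bounds the number of balls $B_j$.
\end{proof}

A \emph{blow-down} is a pointed limit $(X,o)$ of $M_i=(M,d/R_i,p)$ with $R_i\to\infty$. By Lemma \ref{cover}, every such sequence has a convergent subsequence. The set of blow-downs is compact and invariant under rescaling. In $X$ we write $|x|=d(o,x)$.

\begin{pro}\label{wedge}
Every blow-down is a union of finitely many noncompact Alexandrov spaces $X_j$ of curvature $\geq0$, glued at the single point $o$. All rescalings of $X_j$ belong to $\A$.
\end{pro}

\begin{proof}
By Proposition \ref{conf}, Lemma \ref{topo} applies with $\kappa=0$ and $U=X\setminus\{o\}$. So $U$ is locally an $n$-dimensional Alexandrov space of curvature $\geq0$. For $x\neq o$ put
$$
\Omega_x=\{y:d(x,y)<|x|+|y|\}.
$$
All geodesics from $x$ to $\Omega_x$ avoid $o$. Apply \eqref{four} with $x_1=x$, and with $y$ between $x_2$ and $x_3$ on a short geodesic. We find that
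\begin{equation}\label{concave}
d(x,\gamma(t))^2-t^2\ \text{ is concave along every geodesic }\gamma\subset\Omega_x.
\end{equation}

\emph{Step 1: the tangent cone at $o$.} Let $\gamma$ be a geodesic starting at $o$. The excess $|x|+t-d(x,\gamma(t))$ is nonnegative and nondecreasing. Hence $d(x,\gamma(t))^2-t^2$ equals $|x|^2+2|x|t$ on an initial interval. Afterwards it is smaller, and concave by \eqref{concave}. So it is concave throughout. This means that the comparison angle between two geodesics from $o$ is nonincreasing in both side lengths. Therefore angles at $o$ exist, and they dominate comparison angles.

Let $\Sigma$ be the completion of the set of directions at $o$ in the angle metric. It is compact by Lemma \ref{cover}. Using finite nets of directions, as for Alexandrov spaces \cite[Section 10.9]{BBI}, we see that the tangent cone at $o$ is the metric cone $C(\Sigma)$. The approximations send $x$ to $(|x|,\xi)$, where $\xi$ is the direction of any geodesic to $x$.

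This cone is again a blow-down. So it is a geodesic space, and off the vertex it is locally $n$-dimensional of curvature $\geq0$. It follows that points of $\Sigma$ at distance less than $\pi$ are joined by geodesics, and that $\Sigma$ has curvature $\geq1$ locally and dimension $n-1\geq2$. By the globalization and diameter theorems \cite{BGP}, each component $\Sigma_j$, with its length metric, has curvature $\geq1$ and diameter at most $\pi$. So this length metric is the angle metric. Different components are at distance $\pi$, and there are finitely many.

\emph{Step 2: separation.} By Theorem \ref{carron}, there are finitely many loops in $M$ such that every compactly supported closed $1$-form with zero periods on them is exact.

For small $\rho$, Step 1 divides the annulus $\{\rho/2\leq|x|\leq3\rho\}\subset X$ into pieces at mutual distance at least $\rho/2$, one for each $\Sigma_j$. For large $i$ the annulus $\{\rho\leq|x|\leq2\rho\}\subset M_i$ is divided into corresponding pieces $D_{j,i}$. Let $\chi$ be a smooth function on $M_i$ which is $0$ near $\{|x|\leq\rho\}$, is $1$ near $\{|x|\geq2\rho\}$, and satisfies $|\nabla\chi|\leq2/\rho$.

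Fix $j$. The form which equals $d\chi$ on $D_{j,i}$ and $0$ elsewhere is closed and compactly supported. For large $i$ it vanishes on the loops. So it equals $du_i$, where $u_i(p)=0$.

Let $x,y\in X$ be reached from $o$ by geodesics with directions in $\Sigma_j$ and $\Sigma_{j'}$, $j'\neq j$. Assume $|x|,|y|>3\rho$, and let $x_i\to x$, $y_i\to y$. Integrating along curves which approximate these geodesics gives $u_i(x_i)=1$ and $u_i(y_i)=0$. So every curve from $x_i$ to $y_i$ meets $\overline B(p,2\rho)\subset M_i$. Letting $i\to\infty$ and $\rho\to0$, we get $d(x,y)=|x|+|y|$.

Let $X_j$ consist of $o$ and the points reached in directions from $\Sigma_j$. We have shown that $X$ is the union of the closed convex subsets $X_j$, glued at $o$.

\emph{Step 3: $X_j$ has curvature $\geq0$.} Let $x\in X_j$ and let $\gamma$ be a geodesic in $X_j$. We must show that $f(t)=d(x,\gamma(t))^2-t^2$ is concave. By continuity we may assume $x\neq o$.

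A geodesic from $o$ to a point of $X_j\setminus\Omega_x$ makes the angle $\pi$ with a fixed geodesic from $o$ to $x$. Antipodes in $\Sigma_j$ are unique, and by Step 1 two geodesics with angle $0$ agree on their common domain. Hence
$$
d(y,y')=|d_x(y)-d_x(y')|\qquad\text{for }y,y'\in X_j\setminus\Omega_x.
$$
By \eqref{concave} we may assume that $\gamma$ leaves $\Omega_x$. Let $t_1\leq t_2$ be the first and last times with $\gamma(t)\notin\Omega_x$. Then $d_x\circ\gamma$ has constant slope $\pm1$ on $[t_1,t_2]$, so $f$ is affine there. On the two remaining intervals $f$ is concave. It suffices to check that
\begin{equation}\label{kink}
f(t+s)+f(t-s)-2f(t)\leq o(s)\qquad\text{as }s\to0^+
\end{equation}
when $t\in\{t_1,t_2\}$ is an interior time.

If $\gamma(t)\neq o$, let $x'$ be the midpoint of a geodesic from $o$ to $\gamma(t)$. Then $d_x\leq d(x,x')+d_{x'}$, with equality at $\gamma(t)$. By \eqref{concave}, $d_{x'}$ is semiconcave near $\gamma(t)$, and \eqref{kink} follows.

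If $\gamma(t)=o$, let $\alpha_\pm$ be the angles between the geodesic to $x$ and the two halves of $\gamma$. Triangles in $\Sigma_j$ have perimeter at most $2\pi$, so $\alpha_++\alpha_-\leq\pi$. By Step 1,
$$
d(x,\gamma(t\pm s))^2\leq|x|^2+s^2-2|x|s\cos\alpha_\pm,
$$
and \eqref{kink} follows by adding.

\emph{Step 4: $X_j$ is noncompact.} Suppose that it is compact. Then for large $i$ no geodesic of $M_i$ from $p$ through $D_{j,i}$ has length $\diam X_j+1$. So the function $u_i$ of Step 2 has compact support. Fix $x\in X_j\setminus\{o\}$ and $x_i\to x$, and take $\rho$ much smaller than $|x|$.

We return to the unscaled metric $\hat g$. We have $u_i=1$ on $B_i=B(x_i,R_i|x|/400)$. By Lemma \ref{cover}, $D_{j,i}$ is covered by $C$ admissible balls $B$ of radius $\rho R_i/1000$ which meet it, where $C$ is independent of $\rho$. Since $X_j\setminus\{o\}$ is connected, each such $B$ is joined to $B_i$ by a chain of adjacent balls. The lengths of these chains are bounded as $i\to\infty$, and the chains tend to infinity in $M$. By \eqref{chain} and Proposition \ref{conf} 2), $h_B-h_{B_i}\to0$. Proposition \ref{conf} 1) now gives
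$$
\int|\nabla u_i|_g^2dV_g\leq C\big(\rho R_ie^{-h_{B_i}}\big)^{n-2},\qquad\int|u_i|^{\frac{2n}{n-2}}dV_g\geq C^{-1}\big(R_ie^{-h_{B_i}}\big)^n
$$
for large $i$, with $C$ independent of $\rho$. For small $\rho$ this contradicts \eqref{S0}.

Thus $X_j$ contains limits of admissible balls $B(x,|x|/200)$ with $|x|\to\infty$. By the Bishop--Gromov inequality and the choice of $v$, every ball of radius $r$ in $X_j$ has measure at least $vr^n$.
\end{proof}

We do not claim that the spaces $X_j$ are metric cones, or that they are independent of the sequence $R_i$. The following topological consequence is all that we need.

\begin{lem}\label{band}
For each $\Lambda\geq2$ there is $C(\Lambda)>1$ with the following property. For every large $R$ there are a closed topological $(n-1)$-manifold $Q$, possibly disconnected, and an open embedding $e:Q\times\R\to M\setminus B(p,R/C(\Lambda))$ such that
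\begin{gather*}
e(Q\times(-1,1))\supset\{R\leq|x|\leq\Lambda R\},\\
|e|<R\ \text{ on }Q\times(-\infty,-1],\qquad |e|>\Lambda R\ \text{ on }Q\times[1,\infty).
\end{gather*}
Each component of $Q$ is as described in Theorem \ref{main}.
\end{lem}

\begin{proof}
It suffices to show that every sequence $R_i\to\infty$ has a subsequence along which the statement holds with some constant. So let $M_i\to X=\bigcup X_j$. For any $\delta$, the ball $B(x,|x|/1000)\subset M$ is $\delta$-good when $|x|$ is large. By Proposition \ref{reg}, Lemma \ref{glue} applies to every open $\Omega\Subset X_j\setminus\{o\}$. In particular $X_j\setminus\{o\}$ is a topological manifold.

The asymptotic cone of $X_j$ is a metric cone $C(\Sigma)\in\A$, where $\Sigma$ now denotes a compact connected Alexandrov space of curvature $\geq1$. By the stability theorem and \eqref{onto}, there is an open embedding $e_j$ of $B(0,10)\subset C(\Sigma)$ into $X_j$ with
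$$
e_j(B(0,1))\supset\overline B(o,2\Lambda)\cap X_j.
$$
We may assume $e_j(0)=o$. Indeed, if $e_j(0)\neq o$, then the vertex is a manifold point, so the whole cone is a manifold. We then precompose with a homeomorphism, supported in $B(0,1)$, which takes $0$ to $e_j^{-1}(o)$.

It follows that $\Sigma\times\R$ is a topological manifold. We claim that it is homeomorphic to $Q_j\times\R$ for a closed manifold $Q_j$. The space $\Sigma$ is a finite dimensional, locally contractible homology manifold. If $n\leq4$, its spaces of directions are circles or $2$-spheres, so $\Sigma$ is a manifold by the stability theorem. If $n\geq5$, we use Quinn's theorem \cite{Qu}: a connected such space of dimension at least $4$ which has a manifold point is a cell-like image of a manifold $Q_j$. The product map $Q_j\times\R\to\Sigma\times\R$ is then a proper cell-like map between manifolds of dimension at least $5$. By Siebenmann's theorem \cite{Si} these manifolds are homeomorphic. This proves the claim.

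Choose $t_0\in(0,1)$ with $e_j(\overline B(0,t_0))\subset B(o,\frac12)$. The compact sets $e_j(\Sigma\times[t_0/2,6])$ avoid $o$, and they are disjoint for different $j$. By Lemma \ref{glue}, neighborhoods of them embed in $M_i$ within $o(1)$ of the approximations. For large $i$ the images are disjoint and miss a fixed ball about $p$ in $M_i$. The parts with $t\leq t_0$ are mapped into $\{|x|<1\}$, and the parts with $t\geq5$ into $\{|x|>\Lambda\}$. By \eqref{onto}, applied to balls of radius $\frac14$, the parts with $t_0<t<5$ cover $\{1\leq|x|\leq\Lambda\}\subset M_i$.

Finally, identify $\Sigma\times(t_0/2,6)$ with $Q_j\times\R$ so that the two ends keep their order and $\Sigma\times[t_0,5]\subset Q_j\times(-1,1)$. Let $Q=\bigsqcup Q_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In the situation of Lemma \ref{band}, the sets
$$
P_-=\overline B(p,R)\setminus e(Q\times(-1,\infty)),\qquad P_+=P_-\cup e(Q\times[-1,1])
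$$
are compact manifolds with bicollared boundaries $e(Q\times\{-1\})$ and $e(Q\times\{1\})$. They satisfy $P_-\subset B(p,R)$ and $P_+\supset B(p,\Lambda R)$. A compactly supported reparametrization of the $\R$ factor takes $P_-$ to $P_+$.

Put $C_0=C(2)$. Composing these homeomorphisms for $\Lambda=2$ at the radii $R,2R,4R,\dots$, we obtain for all large $R$ and all $R'>R$ a homeomorphism $\Phi_{R,R'}$ of $M$ with
$$
\Phi_{R,R'}=\mathrm{id}\ \text{ on }B(p,R/C_0),\qquad\Phi_{R,R'}(B(p,R))\supset B(p,R').
$$

Now apply Lemma \ref{band} once with $\Lambda=2C_0$ and a large $R$. Set $P_0=P_-$, $P_1=P_+$ and $R_1=2C_0R$. Then
$$
P_{k-1}\subset B(p,R_k/C_0),\qquad B(p,R_k)\subset P_k
$$
for $k=1$. Given these inclusions for $k$, choose $R_{k+1}\geq2R_k$ with $P_k\subset B(p,R_{k+1}/C_0)$, and put $P_{k+1}=\Phi_{R_k,R_{k+1}}(P_k)$. The inclusions then hold for $k+1$, and the $P_k$ exhaust $M$.

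Let $W_k=P_{k+1}\setminus\mathrm{int}\,P_k$. The cobordism $W_0$ is a product. Suppose that $W_{k-1}$ is a product. Then so is $W_{k-1}\cup W_k=\Phi_{R_k,R_{k+1}}(W_{k-1})$. This cobordism is $W_k$ with a collar attached, so it is homeomorphic to $W_k$. By induction every $W_k$ is a product. Hence
$$
M\cong P_0\cup\big(\partial P_0\times[0,\infty)\big)\cong\mathrm{int}\,P_0.
$$
The components of $\partial P_0$ are described by Lemma \ref{band}. The universal cover of each $\Sigma$ again has curvature $\geq1$ and dimension at least $2$. So it is compact, and $\pi_1(\Sigma)$ is finite.
\end{proof}

\section{Examples}

\begin{eg}\label{neck}
\emph{The Sobolev inequality cannot be dropped.} For $\alpha>0$ consider $dt^2+f(t)^2g_{S^{n-1}}$ on $\R\times S^{n-1}$, where $f''=\alpha f^{-2\alpha-1}$, $f(0)=1$ and $f'(0)=0$. Then $f'^2=1-f^{-2\alpha}$ and $K^-=\alpha f^{-2\alpha-2}$. The substitution $s=f^{-\alpha}$ gives
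$$
\int(K^-)^{\frac n2}dV=2\vol(S^{n-1})\,\alpha^{\frac n2-1}\int_0^1\frac{s^{n-1}}{\sqrt{1-s^2}}\,ds.
$$
This tends to $0$ with $\alpha$, because $n\geq3$. On each end the metric is $(1-r^{-2\alpha})^{-1}dr^2+r^2g_{S^{n-1}}$. Cutting off $r^{-2\alpha}$ between $r=T$ and $r=2T$ makes the ends Euclidean and adds $O(T^{-n\alpha})$ to the integral. By scaling, connected sums of flat manifolds can be formed at arbitrarily small cost. So an infinite chain of tori carries complete metrics with $\|K^-\|_{L^{n/2}}$ as small as we like.
\end{eg}

\begin{eg}
\emph{No other exponent works.} Fix a metric on $\R^n\#\mathbb T^n$ which is Euclidean outside the unit ball. Insert rescaled copies into balls $B(x_j,r_j)\subset\R^n$ whose doubles are disjoint and locally finite. The result has infinite topological type, and
$$
\int|Riem|^p\,dV=C\sum_jr_j^{n-2p}.
$$
For any $p\neq n/2$ this is finite for suitable $r_j$.

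The inequality \eqref{S0} holds. To see this, extend a given function from each annulus $B(x_j,2r_j)\setminus B(x_j,r_j)$ to the Euclidean ball, with comparable energy. Then use the Sobolev inequality of $\R^n$ and the scale-invariant Sobolev--Poincar\'e inequality on each inserted piece.
\end{eg}

\begin{eg}
\emph{Ricci curvature is not enough.} Menguy \cite{Me} constructed a complete $4$-manifold with positive Ricci curvature, Euclidean volume growth and infinite second Betti number. Its product with $\R^{n-4}$ has $Ric\geq0$ and Euclidean volume growth, so it satisfies \eqref{S0}.
\end{eg}

\begin{eg}
\emph{All positively curved links occur.} Let $(\Sigma^{n-1},g_\Sigma)$ be closed with sectional curvature $\geq1$. On $\R\times\Sigma$ take $dt^2+f(t)^2g_\Sigma$, where $f>0$ and $f=|t|$ for $|t|\geq1$. The ends are cones, so \eqref{S0} holds, and $K^-$ has compact support. The full curvature tensor is not in $L^{n/2}$ unless $\Sigma$ has constant curvature $1$. For $\Sigma=\mathbb{CP}^2$, the manifold is not homeomorphic to a compact orbifold with finitely many points removed.
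\end{eg}

\end{document}
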